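\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\ocusp}{\omega_{\mathrm{cusp}}}

\title[Existence of Poincar\'e type cscK metrics]{On the existence of Poincar\'e type cscK metrics after blowing up points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a smooth divisor in a compact K\"ahler manifold $X$. We prove that $X\setminus D$ acquires a Poincar\'e type constant scalar curvature K\"ahler (cscK) metric after blowing up finitely many of its points if and only if $D$ has a cscK metric in the restricted class. If points of $D$ may also be blown up, then every pair $(X,D)$ acquires such a metric. For a connected normal crossing curve in a projective surface, we show that the only obstruction to survive blow-ups away from the nodes is a rational component with one or two nodes.
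\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A compact Riemann surface with sufficiently many punctures has a complete metric of constant curvature and finite area. In higher dimensions, the corresponding objects are the complete constant scalar curvature K\"ahler (cscK) metrics with cusps along a divisor $D$ in a compact K\"ahler manifold $X$. When $K_X+D$ is ample, a K\"ahler--Einstein metric of this kind was constructed by Kobayashi \cite{Ko} and Tian--Yau \cite{TY}. In general, existence is tied to a stability condition on the pair, as proposed by Sz\'ekelyhidi \cite{Sz1} and refined by Apostolov, Auvray and Sektnan \cite{AAS}.

Stability is hard to verify, so one asks which obstructions persist when the manifold is blown up. For closed manifolds this question appears in \cite{Sz2}, in analogy with Taubes' theorem on anti-self-dual metrics \cite{Ta}. Kim, LeBrun and Pontecorvo \cite{KLP} treated ruled surfaces. Recently Sj\"ostr\"om Dyrefelt \cite{SD} obtained a cscK birational model of every projective variety, by blowing up the base locus of a pencil. This paper studies the question for complete metrics on $X\setminus D$, where there are also obstructions at infinity.

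\subsection{Poincar\'e type K\"ahler metrics}
Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\ge2$, $D=\sum D_j$ is a simple normal crossing divisor, and $M=X\setminus D$. The standard cusp is
\[
\ocusp=\frac{\sqrt{-1}\,dw\wedge d\bar w}{|w|^2\log^2|w|^2}.
\]

\begin{defn}[\cite{A1}]
Let $\omega_X$ be a K\"ahler form on $X$. A smooth K\"ahler metric $\omega=\omega_X+dd^c\varphi$ on $M$ is of Poincar\'e type in the class $[\omega_X]$ if the following holds in each chart where $D=\{z_1\cdots z_k=0\}$. The metric is quasi-isometric to the product of $k$ standard cusps and a flat factor, the derivatives of $\varphi$ of positive order are bounded for this product, and $\varphi=O\big(1+\sum_{j\le k}\log(-\log|z_j|)\big)$.
\end{defn}

Xu and Zheng \cite{XZ} extended the method of Berman--Berndtsson \cite{BB} to show that a Poincar\'e type cscK metric is unique in its class up to automorphisms. Auvray found the following obstruction at infinity.

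\begin{thm}[{\cite[Theorems 3 and 4 of the arXiv version]{A3}}]\label{thm:auvray}
If $M$ has a Poincar\'e type cscK metric in the class $\Omega$, then each $D_j\setminus\bigcup_{l\ne j}D_l$ has a cscK metric in the class $\Omega|_{D_j}$. This metric is of Poincar\'e type if $D_j$ meets another component.
\end{thm}

Auvray also showed that the mean scalar curvature of $D_j$ must exceed that of $M$ \cite{A2}. Existence results are known for toric pairs \cite{AAS} and for bundles \cite{HS,Sz1}. The gluing theorems of Sektnan \cite{Se} and Feng \cite{F} are the closest earlier work. Like the theorem of Arezzo--Pacard \cite{AP}, they start from a manifold which already has an extremal or cscK metric.

\subsection{Main results}
We write $\pi:\widetilde X\to X$ for a blow-up at finitely many distinct points $p_i$. The exceptional divisors are $E_i$, and $\widetilde D$ is the strict transform of $D$. Our first theorem says that, for a smooth divisor, Theorem \ref{thm:auvray} is the only obstruction which survives blow-ups in $M$.

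\begin{thm}\label{thm:smooth}
Suppose that $D$ is smooth, and let $\Omega$ be any K\"ahler class on $X$. The following are equivalent.
\begin{enumerate}
\item Each component $D_j$ has a cscK metric $\omega_j\in\Omega|_{D_j}$.
\item There are points $p_i\in M$ and numbers $c_i>0$ such that $\pi^*\Omega-\sum c_i[E_i]$ is a K\"ahler class which contains a Poincar\'e type cscK metric on $\widetilde X\setminus\widetilde D$.
\end{enumerate}
Suppose that (1) holds, and let $s_j$ be the scalar curvature of $\omega_j$. Then every sufficiently negative number $\kappa$ occurs as the scalar curvature in (2), with a metric asymptotic to $\omega_j+\frac{2}{s_j-\kappa}\ocusp$ along $D_j$. The $c_i$ can be taken arbitrarily small, and the $p_i$ can be taken in any prescribed dense subset of $M$.
\end{thm}

There is no assumption on stability, on automorphisms of $X$ or $D$, or on the normal bundle of $D$, and $X$ need not be projective. When $n=2$, condition (1) always holds. Taking $X=D\times\mathbb P^1$ shows that every compact cscK manifold is the divisor at infinity of a complete cscK manifold of finite volume. If we also blow up points of $D$, no obstruction is left.

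\begin{cor}\label{cor:all}
For every compact K\"ahler manifold $X$ of dimension $n\ge2$ and every smooth divisor $D$, there is a blow-up at finitely many distinct points such that $\widetilde X\setminus\widetilde D$ has a Poincar\'e type cscK metric.
\end{cor}

For surfaces we can allow crossings. We do not blow up the nodes, since this would make the divisor smooth.

\begin{thm}\label{thm:surface}
Let $X$ be a projective surface and $D$ a connected simple normal crossing curve. The following are equivalent.
\begin{enumerate}
\item There is a blow-up at finitely many distinct points, none of them a node of $D$, such that $\widetilde X\setminus\widetilde D$ has a Poincar\'e type cscK metric.
\item No component of $D$ is a rational curve meeting the other components in exactly one or two points.
\end{enumerate}
\end{thm}

This is deduced from a criterion which holds in all dimensions.

\begin{thm}\label{thm:snc}
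Let $D$ have simple normal crossings. Suppose that $\chi\ge0$ is a smooth closed $(1,1)$-form on $X$ which vanishes near $D$, and that $\Omega=2\pi c_1(K_X+D)+[\chi]$ is a K\"ahler class. Then there are points $p_i$, in any prescribed dense subset of $M$, and numbers $c_i>0$, such that $\pi^*\Omega-\sum c_i[E_i]$ is a K\"ahler class which contains a Poincar\'e type metric of scalar curvature $-n$.
\end{thm}

By \cite{XZ}, each of these metrics is unique in its class up to automorphisms. We do not prescribe the individual numbers $c_i$. For crossings in dimension at least three, we do not obtain a necessary and sufficient condition.

\subsection{Key ingredients}
The construction has three parts.
\begin{enumerate}
\item \emph{Removing an excess of scalar curvature.} Suppose that the scalar curvature is $\kappa+m$ with $m\ge0$. As in \cite{AP}, we insert Burns--Simanca metrics. We place them on a fine net and let their sizes vary, so that each one absorbs the integral of $m$ over its own cell. The relation between size and spacing is the critical one from the theory of perforated domains \cite{CM}. The linear analysis is then local, and no global cokernel appears.

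\item \emph{Stopping before the cusp.} Only finitely many points are allowed, so $m$ must vanish near $D$. Where $m$ is very small there are no bubbles to absorb the errors. We pass those errors to a deformation of the complete end, and the errors of this deformation are in turn absorbed where $m>0$. One fixed point argument handles both exchanges.

\item \emph{Constructing the end.} Along a smooth divisor we open a thin cusp, using a momentum profile in the sense of \cite{HS}, in such a way that the scalar curvature stays above its limit at infinity. We then solve the linearized equation on the end only, so holomorphic vector fields on $D$ cause no obstruction. At crossings we arrange that the end is K\"ahler--Einstein, and we write the equation as a second order system as in \cite{CC}. This system is controlled by the maximum principle and is a contraction in $L^2$, so we need no asymptotic expansion at the corners.
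\end{enumerate}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:glue} contains the gluing result, Proposition \ref{prop:glue}. Its hypothesis is verified for smooth divisors in Section \ref{sec:smooth} and for crossings in Section \ref{sec:snc}. The main results are proved in Section \ref{sec:proofs}. Proposition \ref{prop:glue} also applies to closed manifolds. We use that case only as a tool for Corollary \ref{cor:all}; the subject of this paper is the case $D\neq\emptyset$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We put $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta_\omega=\tr_\omega dd^c$ and $S(\omega)=\tr_\omega\Ric(\omega)$. Thus $\Delta_\omega$ is nonpositive and $S(b\,\ocusp)=-2/b$. The Laplacian of $dd^c|z|^2$ is $\Delta_0$, and distances are normalized so that this metric gives $|z-z'|$. We fix
\[
\gamma=\frac1{10n},\qquad \alpha=\frac\gamma8 .
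\]
We also fix a smooth function $\xi:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and we set $\zeta(z)=\xi(2-2|z|)$ on $\C^n$.

For a closed real $(1,1)$-form $\beta$ we write
\[
S(\omega+\beta)=S(\omega)-P_\omega\beta+Q_\omega(\beta),\qquad
P_\omega\beta=\Delta_\omega\tr_\omega\beta+\langle\Ric(\omega),\beta\rangle_\omega .
\]
We abbreviate $P_\omega(dd^c\varphi)$ to $P_\omega\varphi$. Scalar curvature is a smooth function of the $2$-jet of the metric. Hence, on a unit coordinate ball, and as long as the metrics involved are uniformly positive and bounded in $C^{2,\alpha}$,
\begin{equation}\label{eq:calculus}
\begin{gathered}
\|Q_\omega(\beta)\|\le C\|\beta\|^2,\qquad
\|(P_{\omega+\beta}-P_\omega)\beta'\|\le C\|\beta\|\,\|\beta'\|,\\
\|S(\omega+\beta+\beta')-S(\omega+\beta)-S(\omega+\beta')+S(\omega)\|\le C\|\beta\|\,\|\beta'\|.
\end{gathered}
\end{equation}
Here the norms are $C^\alpha$ on the left and $C^{2,\alpha}$ on the right. On a ball of radius $r$, with scale invariant norms, the right sides acquire a factor $r^{-2}$.

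A $C^{2,\alpha}$ K\"ahler metric of constant scalar curvature is smooth, with interior estimates of all orders. This follows by applying Schauder estimates alternately to $\Delta_\omega\log\det(g_{j\bar k})=-S$ and to the Monge--Amp\`ere equation for a local potential.

\subsection{Quasi coordinates and function spaces}\label{sub:quasi}
A Poincar\'e type metric $\omega$ has uniformly bounded geometry in the quasi coordinates obtained by unwrapping the circles around $D$. These coordinates define the spaces $C^{k,\alpha}(M)$ and $C^\infty(M)=\bigcap_kC^{k,\alpha}(M)$; see \cite{TY,A1}. We use the following known facts.
\begin{enumerate}
\item[(a)] The map $\Delta_\omega-1:C^{k+2,\alpha}(M)\to C^{k,\alpha}(M)$ is an isomorphism. For $f\in C^\infty(M)$, the equation $(\omega+dd^c\varphi)^n=e^{\varphi+f}\omega^n$ has a solution $\varphi\in C^\infty(M)$ with $\omega+dd^c\varphi$ quasi-isometric to $\omega$ \cite{CY,Ko,TY}.
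\item[(b)] If $u\in W^{1,2}(M,\omega)$ has mean zero, then $\|u\|_{L^2}\le C\|du\|_{L^2}$ \cite[Lemma 1.11]{A1}.
\item[(c)] The metric is complete and has finite volume. Hence integration by parts with bounded forms produces no boundary term \cite{Ga}.
\end{enumerate}

\subsection{The Burns--Simanca metric}
Let $\Gamma=\log|z|^2$ if $n=2$, and $\Gamma=-|z|^{4-2n}/(n-2)$ if $n\ge3$. Then $\Delta_0\Gamma=|z|^{2-2n}$, so $\Delta_0^2\Gamma=-C_n\delta_0$ with $C_n>0$. Consequently
\begin{equation}\label{eq:k}
\Delta_0^2(\zeta\Gamma)=-C_n\delta_0+k,\qquad \int_{\C^n}k=C_n,
\end{equation}
where $k$ is smooth and supported in $\{\frac12\le|z|\le1\}$.

The Burns--Simanca metric $\eta=dd^c(|z|^2+\psi)$ is a scalar-flat K\"ahler metric on $\Bl_0\C^n$ \cite{Si,AP}. If $\tau$ is the derivative of its potential with respect to $x=\log|z|^2$, then
\[
\frac{d\tau}{dx}=\tau-(n-1)\tau^{2-n}+(n-2)\tau^{1-n},\qquad \tau>1,\qquad \tau\sim|z|^2\text{ at infinity}.
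\]
It follows that $\psi=\Gamma$ for $n=2$, and that $\psi=\Gamma+O(|z|^{2-2n})$ at infinity for $n\ge3$. Put $\psi_\eps=\eps^2\Gamma$ in the first case and $\psi_\eps(z)=\eps^2\psi(z/\eps)$ in the second. The metric $\eta_\eps=dd^c(|z|^2+\psi_\eps)$ is isometric to $\eps^2\eta$ and has class $-2\pi\eps^2[E]$. With all derivatives, we have
\begin{equation}\label{eq:psi}
\begin{aligned}
dd^c\psi_\eps&=O\big((\eps/|z|)^{2n-2}\big)&&\text{for }|z|\ge\eps,\\
\psi_\eps&=\eps^{2n-2}\Gamma+O(\eps^{2n})&&\text{for }\tfrac12\le|z|\le1 .
\end{aligned}
\end{equation}

Let $r=(\eps^2+|z|^2)^{1/2}$. The \emph{local norm} of order $l$ of a tensor at a point is its $C^{l,\alpha}$ norm for $\eta_\eps$ on a ball of radius $cr$, with each derivative and the H\"older quotient scaled by the corresponding power of $r$. The weighted norm $\|\cdot\|_{l,\mu}$ is the supremum of $r^{-\mu}$ times the local norm.

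\begin{lem}[{\cite[Section 5]{AP}}]\label{lem:bubble}
If $\|f\|_{0,-7/2}<\infty$, there is a unique $\varphi$ with $P_{\eta_\eps}\varphi=f$, with finite norm $\|\varphi\|_{4,1/2}$, and with mean zero on $E$. Moreover $\|\varphi\|_{4,1/2}\le C\|f\|_{0,-7/2}$, with $C$ independent of $\eps$.
\end{lem}

\begin{proof}
We recall the argument. By scaling we may take $\eps=1$. Since $\eta$ is scalar-flat, $P_\eta=\mathcal D^*\mathcal D$ with $\mathcal D=\bar\partial\nabla^{1,0}$. This operator is asymptotic to $\Delta_0^2$, so it is Fredholm for non-integer weights \cite{LM,MP}. Its cokernel in weight $\frac12$ is its kernel in the negative weight $4-2n-\frac12$. Integration by parts shows that an element of this kernel has a holomorphic gradient. The gradient decays at infinity, so it vanishes by Hartogs' theorem, and the cokernel is zero. The homogeneous solutions of $\Delta_0^2$ between the two weights are spanned by $1$ and $\Gamma$. So the index in weight $\frac12$ is one, and the kernel consists of the constants.
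\end{proof}

\begin{lem}\label{lem:kahler}
Let $\omega_X$ be a K\"ahler form on $X$. There is $c>0$ such that, if $\ell\le c$, the points $p_i$ are at mutual distance at least $\ell$, and $0<c_i\le c\ell^2$, then $\pi^*[\omega_X]-\sum c_i[E_i]$ is a K\"ahler class.
\end{lem}

\begin{proof}
Take normal coordinates $z_i$ at $p_i$ and put $2\pi\eps_i^2=c_i$. Consider
\[
\pi^*\omega_X+\sum_i dd^c\big(\zeta(3z_i/\ell)\,\psi_{\eps_i}(z_i)\big),
\]
extended across the $E_i$. When $n=2$, first subtract $\eps_i^2\log\ell^2$ from $\psi_{\eps_i}$. By \eqref{eq:psi}, this form is uniformly close to $\eta_{\eps_i}$ on $\{|z_i|\le\ell/3\}$. Elsewhere it equals $\omega_X$.
\end{proof}

\section{Removing an excess of scalar curvature}\label{sec:glue}

In this section $M$ is any complex manifold of dimension $n\ge2$. The next definition expresses that the scalar curvature is at least $\kappa$, that equality holds near infinity, and that the scalar curvature can be adjusted where it is close to $\kappa$.

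\begin{defn}\label{def:adm}
Let $\kappa\in\R$. An admissible family consists of a smooth compactly supported function $m\ge0$, a compact set $K$ whose interior contains $\supp m$, a number $\nu>0$, and $C^{2,\alpha}$ K\"ahler metrics $\omega_h$ on $M$. The metrics are indexed by the functions $h$ with $\supp h\subset K$ and $\|h\|_{C^\alpha}\le\nu$. We require:
\begin{enumerate}
\item[(A1)] The function $F_h=S(\omega_h)-\kappa-h$ satisfies $\frac12m\le F_h\le2m$ on $M$.
\item[(A2)] The metrics $\omega_h$ are bounded in $C^{2,\alpha}(K)$, and $h\mapsto\omega_h$ is continuous from the uniform topology to $C^2(K)$.
\end{enumerate}
\end{defn}

Our goal in this section is the following.

\begin{prop}\label{prop:glue}
Fix an admissible family and a dense subset of $M$. For every sufficiently small $\ell>0$ there are finitely many points $p_i\in\supp m$ in this subset, at mutual distance at least $\ell$, a parameter $h$, and a smooth K\"ahler metric $\widetilde\omega$ on the blow-up $\widetilde M$ at these points, such that
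\[
S(\widetilde\omega)=\kappa .
\]
Away from the $E_i$ we have $\widetilde\omega=\omega_h+dd^cu$, where $u$ is supported in $K$. In local coordinates $z$ centred at $p_i$, the function $u-\frac{c_i}{2\pi}\log|z|^2$ is bounded, where $0<c_i\le C\ell^{2+2/(n-1)}$.
\end{prop}

Below, the constants $C$ are independent of $\ell$ and of the parameters $h,a,v$ which we now introduce.

\subsection{Points, charts and parameters}
Choose an open set whose closure $K_1$ lies in the interior of $K$ and which contains $\supp m$. Choose a smooth function $\varrho$, supported in $K_1$, which equals $1$ near $\supp m$. From now on distances are measured with $\ell^{-2}\omega_0$, where $\omega_0$ is the metric with $h=0$. We write $|\cdot|_l$ for the $C^{l,\alpha}$ norm at this scale. Put
\[
g=\ell^{-2}\omega_h,\qquad R=\ell^{-\gamma}.
\]

Among the points of the dense subset in the interior of $K_1$, take a maximal family $\{p_i\}$ with mutual distances at least $4$. There are functions $\theta_i\ge0$, supported in $B(p_i,5)$ and with uniformly bounded derivatives, such that $\sum\theta_i=1$ on $K_1$, $\theta_i\le1$, and $\theta_i\ge c(n)>0$ on $B(p_i,1)$. We blow up only the points with index in
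\[
I=\{i:\ m(p_i)\ge\ell^{\gamma/2}\}.
\]
None of these choices depends on $h$.

Starting from a fixed finite atlas, make the quadratic change of coordinates determined by the $1$-jet of $\omega_h$ at $p_i$, and rescale. This gives holomorphic coordinates $z_i$ centred at $p_i$, defined for $|z_i|<c/\ell$ and depending continuously on $h$, such that
\begin{equation}\label{eq:q}
g=dd^c|z_i|^2+q_i,\qquad q_i(0)=0,\quad \partial q_i(0)=0,\quad |\partial^2q_i|_0\le C\ell^2 .
\end{equation}
Here $\partial$ denotes the coordinate derivatives of the coefficients. We put $k_i=k(z_i)$. For a function $f$ on $M$ we define
\[
\lambda_i(f)=C_n^{-1}\int\theta_if\,dV_{z_i},
\]
where $dV_{z_i}$ is Lebesgue measure in the chart.

We only consider $h$ which tend to zero with $\ell$, so the charts are almost isometric on balls of fixed radius. The function $m$ varies by $O(\ell)$ on $\supp\theta_i$. By (A1), there is a constant $C_0$ such that, for small $\ell$,
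\begin{equation}\label{eq:lambda}
\begin{aligned}
2C_0^{-1}m(p_i)\le\lambda_i(F_h)&\le\tfrac12C_0\,m(p_i)&&(i\in I),\\
0\le\lambda_i(F_h)&\le C\ell^{\gamma/2}&&(i\notin I).
\end{aligned}
\end{equation}
The sizes of the bubbles are given by
\[
\eps_i^{2n-2}=\ell^2a_i,\qquad C_0^{-1}m(p_i)\le a_i\le C_0\,m(p_i)\qquad(i\in I).
\]
In particular
\begin{equation}\label{eq:sizes}
c\,\ell^{1+\gamma/4}\le\eps_i\le C\ell^{1/(n-1)} .
\end{equation}

On $\widetilde M$ we define $\|\cdot\|_{l,\mu}$ as follows. On the sets $\{|z_i|\le1\}$, $i\in I$, we use the weighted norms of $\eta_{\eps_i}$. Elsewhere we use $|\cdot|_l$ and put $r=1$. To fix these norms we take $h=0$ and $a_i=m(p_i)$; the other choices give uniformly equivalent norms. We identify functions and forms on $M$ with their pull-backs. They satisfy $\|\cdot\|_{l,0}\le C|\cdot|_l$ for $l\le2$. By \eqref{eq:q}, the local norm of order $2$ of $q_i$ is at most $C\ell^2r^2$ on $\{|z_i|\le1\}$.

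\subsection{The approximate metric}
Define
\[
g_a=g+\sum_{i\in I}dd^c\big(\zeta(z_i)\psi_{\eps_i}(z_i)\big).
\]
On $\{|z_i|\le\frac12\}$ this form equals $\eta_{\eps_i}+q_i$, so it extends across $E_i$. On $\{|z_i|\le1\}$ the difference $g_a-\eta_{\eps_i}$ has local norm $O(\ell^2)$. Hence $g_a$ is a K\"ahler metric on $\widetilde M$.

\begin{lem}\label{lem:approx}
We have
\[
\Big\|\ell^{-2}\big(S(g_a)-S(g)\big)+\sum_{i\in I}a_ik_i\Big\|_{0,-7/2}\le C\ell^\gamma .
\]
\end{lem}

\begin{proof}
We work near one point and drop the index. On $\{|z|\le2\eps\}$, both $S(g)$ and $S(\eta_\eps+q)$ have local norm $O(\ell^2)$. On $\{\eps\le|z|\le\frac12\}$, apply the last inequality of \eqref{eq:calculus} to the flat metric, with $\beta=dd^c\psi_\eps$ and $\beta'=q$. Since $\eta_\eps$ is scalar-flat, the local norm of $S(g_a)-S(g)$ is at most $C\ell^2(\eps/r)^{2n-2}$. The function $k$ vanishes on both regions, so they contribute at most $C\eps^2$ to the weighted norm.

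On $\{\frac12\le|z|\le1\}$, both $q$ and $dd^c(\zeta\psi_\eps)$ are $O(\ell^2)$. By \eqref{eq:k} and \eqref{eq:psi},
\[
S(g_a)-S(g)=-\Delta_0^2(\zeta\psi_\eps)+O(\ell^4)=-\ell^2ak+O(\ell^2\eps^2+\ell^4).
\]
The lemma now follows from \eqref{eq:sizes}.
\end{proof}

\subsection{The linearized equation between the bubbles}
The next lemma solves the linearized equation modulo the functions $k_i$. Here $i$ runs over the whole net.

\begin{lem}\label{lem:outer}
There is a linear operator $\mathsf O$, acting on $C^\alpha$ functions $f$ on $M$ supported in $K_1$, such that $\mathsf Of$ is supported within distance $2R$ of $K_1$ and
\[
\|dd^c\mathsf Of\|_{2,0}\le CR|f|_0,\qquad
\Big\|P_{g_a}\mathsf Of-f+\sum_i\lambda_i(f)k_i\Big\|_{0,-7/2}\le C\ell^\gamma|f|_0 .
\]
\end{lem}

\begin{proof}
Assume $|f|_0=1$. By \eqref{eq:k}, the function $f_i=\theta_if-\lambda_i(f)k_i$ has integral zero in the chart $z_i$. Put
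\[
u_i=-C_n^{-1}\,\Gamma*f_i,\qquad \mathsf Of=\sum_i\zeta(z_i/R)\,u_i .
\]
Then $\Delta_0^2u_i=f_i$, and $u_i$ is bounded in $C^{4,\alpha}(\{|z_i|\le20\})$. Because $f_i$ has integral zero,
\[
|\partial^lu_i|\le C_l|z_i|^{3-2n-l}\qquad\text{for }|z_i|\ge10 .
\]
So the $C^{2,\alpha}$ norm of $dd^c(\zeta(z_i/R)u_i)$ near a point is at most $C(1+|z_i|)^{1-2n}$. A ball of radius $s\in[1,2R]$ contains at most $Cs^{2n}$ points of the net. Summing over $i$ gives $|dd^c\mathsf Of|_2\le CR$.

The function $\Delta_0^2(\zeta(z_i/R)u_i)-f_i$ is supported in $\{|z_i|\le R\}$, and its $C^1$ norm is at most $CR^{-2n-1}$. At most $CR^{2n}$ of these functions are nonzero near a given point, so their sum is $O(R^{-1})$. By \eqref{eq:q}, $q_i$ is $O(\ell^2R^2)$ in $C^{2,\alpha}$ on $\{|z_i|\le R\}$. Thus replacing $\Delta_0^2$ by $P_g$ in each chart costs $O(\ell^2R^3)$ in total. We obtain
\[
\Big|P_g\mathsf Of-f+\sum_i\lambda_i(f)k_i\Big|_0\le C(R^{-1}+\ell^2R^3)\le C\ell^\gamma .
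\]

It remains to replace $g$ by $g_a$, which matters only on $\{|z_i|\le1\}$ for $i\in I$. There, $(P_{g_a}-P_g)\mathsf Of$ has local norm at most $CRr^{-2}(\eps_i/r)^{2n-2}$. For $|z_i|\ge\eps_i$ this follows from \eqref{eq:calculus} and \eqref{eq:psi}. For $|z_i|\le2\eps_i$ each of the two terms satisfies the bound separately. The weighted norm is therefore at most $CR\max\eps_i^{3/2}\le C\ell^\gamma$.
\end{proof}

\subsection{The linearized equation on the bubbles}

\begin{lem}\label{lem:inner}
There are linear operators $\mathsf I$ and $\mathsf J$, acting on functions $v$ on $\widetilde M$ supported over $K_1$, with the following properties. The function $\mathsf Iv$ is supported in $\bigcup_{i\in I}\{|z_i|\le1\}$, and $\mathsf Jv$ is a function on $M$ supported in $K_1$. Moreover
\begin{gather*}
\|dd^c\mathsf Iv\|_{2,-3/2}+|\mathsf Jv|_0\le C\|v\|_{0,-7/2},\\
\|P_{g_a}\mathsf Iv-v+\mathsf Jv\|_{0,-7/2}\le C\ell^2\|v\|_{0,-7/2}.
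\end{gather*}
\end{lem}

\begin{proof}
For $i\in I$, regard $\zeta(2z_i)v$ as a function on $\Bl_0\C^n$. Let $\varphi_i$ be the solution of $P_{\eta_{\eps_i}}\varphi_i=\zeta(2z_i)v$ given by Lemma \ref{lem:bubble}. Set
\[
\mathsf Iv=\sum_{i\in I}\zeta(z_i)\varphi_i,\qquad
\mathsf Jv=v-\sum_{i\in I}P_{\eta_{\eps_i}}\big(\zeta(z_i)\varphi_i\big).
\]
The function $\mathsf Jv$ vanishes on each $\{|z_i|\le\frac14\}$, $i\in I$, and $r$ is comparable to $1$ elsewhere. This gives the first estimate. The second follows from \eqref{eq:calculus}, because $g_a-\eta_{\eps_i}$ has local norm $O(\ell^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:glue}}
Let $\mathcal K$ be the set of triples $(h,a,v)$ such that
\begin{gather*}
\supp h\subset K,\qquad \|h\|_{C^\alpha}\le\ell^{\gamma/4},\qquad
C_0^{-1}m(p_i)\le a_i\le C_0\,m(p_i)\quad(i\in I),\\
\supp v\subset\pi^{-1}(K_1),\qquad \|v\|_{0,-7/2}\le\ell^{3\gamma/4}.
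\end{gather*}
The norm of $h$ is the unscaled one of Definition \ref{def:adm}. The set $\mathcal K$ is convex, and it is compact in the uniform topology.

\medskip\noindent\textbf{Step 1: the equation.}
For $(h,a,v)\in\mathcal K$ put
\[
f=F_h+\mathsf Jv,\qquad \varphi=\ell^2(\mathsf Iv+\mathsf Of),\qquad
\widetilde\omega=\ell^2(g_a+dd^c\varphi).
\]
By (A1) and (A2), $f$ is supported in $K_1$ and $|f|_0\le C$. The local norm of $dd^c\varphi$ is therefore at most $C\ell^2Rr^{-3/2}$. By \eqref{eq:sizes}, this is at most $C\ell^{1/2-11\gamma/8}$, which tends to zero. So $\widetilde\omega$ is a K\"ahler metric, and \eqref{eq:calculus} gives
\[
\ell^{-2}\|Q_{g_a}(dd^c\varphi)\|_{0,-7/2}\le C\ell^2R^2\sup r^{-3/2}\le C\ell^{1/2-19\gamma/8}\le C\ell^\gamma .
\]
We have $\ell^{-2}S(g)=\kappa+F_h+h$. Combining this with Lemmas \ref{lem:approx}, \ref{lem:outer} and \ref{lem:inner}, we find
\begin{align*}
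S(\widetilde\omega)
&=\kappa+F_h+h-\sum_{i\in I}a_ik_i-(v-\mathsf Jv)-\Big(f-\sum_i\lambda_i(f)k_i\Big)+\mathcal E\\
&=\kappa+h-v+\sum_{i\in I}(\lambda_i(f)-a_i)k_i+\sum_{i\notin I}\lambda_i(f)k_i+\mathcal E .
\end{align*}
The remainder satisfies $\|\mathcal E\|_{0,-7/2}\le C\ell^\gamma$. It is supported over $K$, since $R\ell\to0$.

Define a new triple by
\[
h'=-(1-\varrho)\mathcal E-\sum_{i\notin I}\lambda_i(f)k_i,\qquad
a_i'=\lambda_i(f),\qquad v'=\varrho\,\mathcal E .
\]
Then
\begin{equation}\label{eq:fixed}
S(\widetilde\omega)-\kappa=(h-h')+(v'-v)+\sum_{i\in I}(a_i'-a_i)k_i .
\end{equation}

\medskip\noindent\textbf{Step 2: the new triple lies in $\mathcal K$.}
First, $\|v'\|_{0,-7/2}\le C\ell^\gamma\le\ell^{3\gamma/4}$ for small $\ell$. Next, $|\lambda_i(\mathsf Jv)|\le C\ell^{3\gamma/4}$. For $i\in I$ this is negligible compared with $m(p_i)\ge\ell^{\gamma/2}$, so $a_i'$ lies in the required interval by \eqref{eq:lambda}.

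For $i\notin I$ we get $|\lambda_i(f)|\le C\ell^{\gamma/2}$. The supports of the $k_i$ are disjoint, and $1-\varrho$ vanishes near all the bubbles. So $h'$ is a function on $M$, supported in $K$, with $|h'|_0\le C\ell^{\gamma/2}$. Returning to the original scale costs a factor $\ell^{-\alpha}$. Hence
\[
\|h'\|_{C^\alpha}\le C\ell^{\gamma/2-\alpha}=C\ell^{3\gamma/8}\le\ell^{\gamma/4}.
\]

\medskip\noindent\textbf{Step 3: the fixed point.}
Fix $\ell$, and take a sequence in $\mathcal K$ which converges uniformly. By (A2), the metrics converge in $C^2(K)$, the charts converge smoothly, and the functions $F_h$ converge uniformly. The functions $\varphi_i$ of Lemma \ref{lem:inner} are bounded in the norm $\|\cdot\|_{4,1/2}$. Any subsequential limit solves the limiting equation with the same normalization. By the uniqueness in Lemma \ref{lem:bubble}, the $\varphi_i$ converge in $C^4_{\mathrm{loc}}$. Hence $f$ converges uniformly. The convolutions $u_i$ then converge locally uniformly, and so in $C^4_{\mathrm{loc}}$ by their $C^{4,\alpha}$ bounds. It follows that $\mathcal E$ converges uniformly.

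Thus $(h,a,v)\mapsto(h',a',v')$ is a continuous map from $\mathcal K$ to itself. By Schauder's theorem it has a fixed point. There, \eqref{eq:fixed} gives $S(\widetilde\omega)=\kappa$, and $\widetilde\omega$ is smooth by elliptic regularity. The remaining assertions hold with $c_i=2\pi\ell^2\eps_i^2$. \qed

\section{Cusps along a smooth divisor}\label{sec:smooth}

In this section $D$ is smooth, and $\omega_j\in\Omega|_{D_j}$ has constant scalar curvature $s_j$. Let $t$ be a smooth function on $M$ which equals $\log(-\log\operatorname{dist}(\cdot,D)^2)$ near $D$, the distance being taken for a K\"ahler metric on $X$. We put $C^{l,\alpha}_\delta=e^{-\delta t}C^{l,\alpha}(M)$ and
\[
b_j=\frac2{s_j-\kappa}.
\]
We will prove:

\begin{prop}\label{prop:smooth}
For every sufficiently negative $\kappa$ there is an admissible family $\omega_h=\omega+dd^cu_h$ on $M$. Here $\omega$ is a Poincar\'e type metric in the class $\Omega$, asymptotic to $\omega_j+b_j\ocusp$ along $D_j$, and $u_h\in C^{4,\alpha}_\delta$ for some $\delta>0$.
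\end{prop}

\subsection{A metric whose scalar curvature exceeds its limit}

\begin{lem}\label{lem:super}
For every sufficiently negative $\kappa$ there is a Poincar\'e type metric $\omega$ in the class $\Omega$ with $S(\omega)>\kappa$ everywhere. In charts $(z,w)$ with $D_j=\{w=0\}$, it satisfies
\begin{equation}\label{eq:asymp}
\omega=\omega_j+b_j\ocusp+O(e^{-t/2}),\qquad S(\omega)-\kappa=O(e^{-t}),
\end{equation}
with all derivatives in quasi coordinates.
\end{lem}

\begin{proof}
\textbf{Step 1: the background.} Let $\sigma$ be a defining section of $D$. We first choose a K\"ahler form $\omega_X\in\Omega$ with $\omega_X|_{D_j}=\omega_j$. To do so, start with any K\"ahler form $\omega'\in\Omega$, and extend the potentials of the $\omega_j$ to a smooth function $f_1$ on $X$. For large $A$, the function $f_1+A|\sigma|^2$ is strictly $\omega'$-plurisubharmonic on a neighbourhood of $D$. Take its regularized maximum with $A^{-1}\log|\sigma|^2+A'$, where $A'$ is so large that the latter function dominates near the boundary of that neighbourhood. This gives a potential for $\omega_X$. We then choose the Hermitian metric on $\mathcal O(D)$ so that $|d\sigma|_{\omega_X}=1$ along $D$.

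\medskip\noindent\textbf{Step 2: the profile.} For a large constant $L$, put
\[
\Theta(\tau)=\frac{\tau^2}{1+\tau}+\xi\Big(\frac\tau L-1\Big)\frac{\tau}{1+\tau},\qquad\tau>0 .
\]
Then $\Theta=\tau$ for $\tau\ge2L$. Also $\Theta''=2(1+\tau)^{-3}$ for $\tau\le L$, and $\Theta''=O(L^{-2})$ for $\tau\ge L$. We fix $L$ so that
\begin{equation}\label{eq:profile}
2-\Theta''(\tau)\ge c\,\tau\qquad(0<\tau\le4L)
\end{equation}
for some $c>0$. Define $\tau(x)$ and $H(x)$ on $\R$ by $\tau'=\Theta(\tau)$ and $H'=\tau$, with $\tau=H=e^x$ for $x\ge\log2L$. Put $f=H-e^x$.

The metric $dd^cH(\log|w|^2)$ on $\C^*$ has scalar curvature $-\Theta''(\tau)$. For $\tau\le L$ we have $x=-\tau^{-1}+\log\tau+\text{const}$ and $H=\log\tau+\tau+\text{const}$. So, as $x\to-\infty$,
\begin{equation}\label{eq:tau}
\tau=|x|^{-1}\big(1+O(|x|^{-1}\log|x|)\big),\qquad f=-\log|x|+O(1),\qquad f^{(l)}=O(\tau^l)\quad(l\ge1).
\end{equation}
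Near $D_j$, with $b=b_j$, we define
\[
\omega=\omega_X+b\,dd^cf\big(\log(|\sigma|^2/b)\big).
\]
Note that $b\to0$ as $\kappa\to-\infty$. The added term is supported in $\{|\sigma|^2\le2Lb\}$. Outside these sets, $S(\omega)=S(\omega_X)>\kappa$ once $\kappa$ is sufficiently negative.

\medskip\noindent\textbf{Step 3: comparison with a product.} At a point of $D_j$, choose coordinates with $D_j=\{w=0\}$ in which $\omega_X$ has a potential $\Psi=|z|^2+|w|^2+O(|(z,w)|^3)$. Then $|\sigma|^2=|w|^2e^{-q}$, where $q$ is smooth and $q(0)=0$. Write $(z,w)=b^{1/2}(z',w')$ and $x=\log|w'|^2$. We work on $\{|z'|\le1,\ |w'|^2\le4L\}$; these sets cover the support of the added term.

The product metric $\omega_{\mathrm{pr}}=\omega_j+b\,dd^cH(x)$ has scalar curvature $s_j-b^{-1}\Theta''(\tau)$. Near a point $w'_0$ where $\tau=\tau_0$, use the quasi coordinates $z'$ and $y=\tau_0\log(w'/w_0')$, with $|y|$ less than a small fixed constant. In these coordinates $\tau$ is comparable to $\tau_0$, and $b^{-1}\omega_{\mathrm{pr}}$ has uniformly bounded geometry.

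The form $b^{-1}(\omega-\omega_{\mathrm{pr}})$ has the potential
\[
b^{-1}\big[\Psi(z,w)-\Psi(z,0)-|w|^2\big]+\big[f(x-q)-f(x)\big].
\]
The first term is $O(b^{1/2})$ in every $C^l$ norm in $(z',w')$, and it vanishes on $\{w'=0\}$. Since $|w'|=O(\tau^l)$ for all $l$, it is $O(b^{1/2}\tau)$ in every $C^l$ norm in $(z',y)$. The second term equals $-q\int_0^1f'(x-sq)\,ds$. It satisfies the same bound, by \eqref{eq:tau} and because $q=O(b^{1/2})$.

Thus $\omega$ is positive for small $b$, and
\[
S(\omega)-\kappa=b^{-1}\big(2-\Theta''(\tau)+O(b^{1/2}\tau)\big),
\]
with constants independent of $b$. By \eqref{eq:profile}, this is positive for small $b$. For fixed $b$, the same estimates and \eqref{eq:tau} give \eqref{eq:asymp} and show that $\omega$ is of Poincar\'e type.
\end{proof}

\subsection{A right inverse on the end}
From now on $\kappa$ and $\omega$ are fixed. The decomposition along the circles in the next proof follows Auvray \cite{A2,A3}.

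\begin{lem}\label{lem:end}
There are $\delta\in(0,\frac12)$, a number $T$, and a bounded linear operator $\mathsf R:C^{0,\alpha}_\delta\to C^{4,\alpha}_\delta$ such that $P_\omega\mathsf Rf=f$ on $\{t\ge T\}$. The operator is also bounded when $\alpha$ is replaced by $\alpha/2$.
\end{lem}

\begin{proof}
The components of $D$ can be treated separately, so we assume that there is only one. The normal exponential map identifies the end with $(T_0,\infty)\times Y$, where $Y\to D$ is the unit normal circle bundle. Let $\vartheta$ be a connection form on $Y$, and let $g_D$ be the Riemannian metric of $\omega_j$. Consider the circle invariant metric
\[
\hat g=g_D+b\big(\tfrac12dt^2+2e^{-2t}\vartheta^2\big).
\]
In a holomorphic chart, the base and fibre coordinates of the normal bundle are $z+O(|w|)$ and $c(z)w+O(|w|^2)$, with $c$ smooth and nowhere zero. So \eqref{eq:asymp} shows that the Riemannian metric of $\omega$ is $\hat g+O(e^{-t/2})$, with all derivatives. Extend $\hat g$ to a complete invariant metric on $\R\times Y$ which is cylindrical for $t\le0$. Let $\hat\Delta$ be half its Laplace--Beltrami operator.

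The Ricci tensor of $\omega$ is invariant under the complex structure. Hence $P_\omega$ can be written in terms of the Riemannian Laplacian, Ricci tensor and Hessian alone. This has two consequences, both up to operators of order at most four with coefficients $O(e^{-t/2})$.
\begin{enumerate}
\item On invariant functions, $P_\omega$ agrees with
\[
P_0=(A+\Delta_{\omega_j})^2-\frac2bA+\langle\Ric(\omega_j),dd^c_D\,\cdot\,\rangle,\qquad A=b^{-1}(\partial_t^2-\partial_t).
\]
\item On all functions, $P_\omega$ agrees with $(\hat\Delta-1)^2$ plus an operator of order two with bounded coefficients.
\end{enumerate}

The operator $P_0$ is elliptic and translation invariant on $\R\times D$. It is therefore an isomorphism $e^{-\delta t}C^{4,\alpha}\to e^{-\delta t}C^{0,\alpha}$ for all $\delta$ outside a discrete set \cite{LM,MP}. For small $\delta>0$ we have $(\hat\Delta-1)e^{-\delta t}\le-\frac12e^{-\delta t}$. By the maximum principle and Schauder estimates, $\hat\Delta-1$ is then an isomorphism between the corresponding weighted spaces on $\R\times Y$. We fix $\delta$ with both properties.

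Let $f$ be supported in $\{t\ge T-1\}$. Write $f=f_0+f_\perp$, where $f_0$ is its average along the circles. Put
\[
\varphi_0=P_0^{-1}f_0,\qquad \varphi_\perp=(\hat\Delta-1)^{-2}f_\perp,\qquad
\mathsf R_0f=\xi(t-T/2)\,(\varphi_0+\varphi_\perp).
\]
The norm of $\mathsf R_0$ is bounded independently of $T$. The function $\varphi_\perp$ has average zero on each circle, and so do its derivatives in an invariant frame. The circles have length $O(e^{-t})$. Hence the $C^3$ norm of $\varphi_\perp$ near a point is at most $Ce^{-t}$ times its $C^4$ norm nearby.

By (1) and (2), the operator
\[
\mathsf Ef=\xi(t-T+1)\,(P_\omega\mathsf R_0f-f)
\]
has norm at most $Ce^{-T/2}$ on the functions in $C^{0,\alpha}_\delta$ supported in $\{t\ge T-1\}$. The same holds with exponent $\alpha/2$. For large $T$ we can take
\[
\mathsf Rf=\mathsf R_0(1+\mathsf E)^{-1}\big(\xi(t-T+1)f\big).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:smooth}}
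Let $e\in C^{0,\alpha}_\delta$ be small. By \eqref{eq:calculus} and the contraction principle, the equation
\[
f=-e+Q_\omega(dd^c\mathsf Rf)
\]
has a unique small solution. The function $u(e)=\mathsf Rf$ satisfies
\[
S(\omega+dd^cu(e))=S(\omega)+e\quad\text{on }\{t\ge T\},\qquad
\|u(e)\|_{C^{4,\alpha}_\delta}\le C\|e\|_{C^{0,\alpha}_\delta}.
\]
The same argument works with exponent $\alpha/2$ and gives the same solution. So $u(e)$ is also Lipschitz in $e$ for that exponent.

Let $m_1=S(\omega)-\kappa>0$. For $T'>T$ put
\[
e_0=-\xi(t-T')\,m_1,\qquad m=m_1+e_0 .
\]
Then $m\ge0$ is smooth and has compact support. By \eqref{eq:asymp}, $e_0\to0$ in $C^{0,\alpha}_\delta$ as $T'\to\infty$. Set $K=\{t\le T'+2\}$ and $u_h=u(e_0+h)$.

On $\{t\ge T\}$ we have $F_h=m$. On the compact set $\{t\le T\}$, the function $m=m_1$ has a positive lower bound independent of $T'$, while $|F_h-m|\le C(\|e_0\|+\|h\|)$ in the norm of $C^{0,\alpha}_\delta$. So (A1) holds if we first take $T'$ large and then $\nu$ small. Finally, a uniformly convergent sequence of parameters $h$ converges in $C^{\alpha/2}$, which gives (A2). \qed

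\section{Cusps with normal crossings}\label{sec:snc}

In this section $D$, $\chi$ and $\Omega$ are as in Theorem \ref{thm:snc}. The result we need is:

\begin{prop}\label{prop:snc}
If $\chi\not\equiv0$, there is an admissible family $\omega_h=\omega+dd^cu_h$ on $M$ with $\kappa=-n$. Here $\omega$ is a Poincar\'e type metric in the class $\Omega$, and $u_h\in C^{4,\alpha}(M)$.
\end{prop}

\subsection{A twisted K\"ahler--Einstein metric}
The following is the construction of \cite{Ko,TY}, with a smooth twisting form.

\begin{lem}\label{lem:tke}
There is a Poincar\'e type metric $\omega$ in the class $\Omega$ with $\Ric(\omega)=-\omega+\chi$.
\end{lem}

\begin{proof}
Let $\omega_X\in\Omega$ be K\"ahler, let $\sigma_j$ define $D_j$, and put $\rho_j=A-\log|\sigma_j|^2$. For large $A$, the form $\omega_P=\omega_X-2\sum dd^c\log\rho_j$ is a Poincar\'e type metric \cite[Lemma 1.1]{A1}. Its volume form is $e^{f_1}\omega_X^n/\prod|\sigma_j|^2\rho_j^2$ with $f_1\in C^\infty(M)$. Hence $\Ric(\omega_P)+\omega_P-\chi+dd^cf_1$ extends to a smooth form on $X$. This form is exact by the choice of $\Omega$. So $\Ric(\omega_P)+\omega_P-\chi=dd^cf$ with $f\in C^\infty(M)$. Solve $(\omega_P+dd^c\varphi)^n=e^{\varphi+f}\omega_P^n$ by Section \ref{sub:quasi}(a), and take $\omega=\omega_P+dd^c\varphi$.
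\end{proof}

We put $m=\tr_\omega\chi=S(\omega)+n$. This function is smooth and nonnegative, and it has compact support. Fix a compact set $K\subset M$ whose interior contains $\supp m$. Fix also a smooth function $\mu\ge0$, not identically zero, with compact support in $\{m>0\}$.

\subsection{A second order system}
Let $G\in C^{2,\alpha}(M)$ be small. By Section \ref{sub:quasi}(a) and the implicit function theorem, there is a unique small $\varphi_G$ such that $\omega^G=\omega+dd^c\varphi_G$ satisfies
\begin{equation}\label{eq:MA}
(\omega^G)^n=e^{\varphi_G-G}\omega^n,\qquad \|\varphi_G\|_{C^{4,\alpha}}\le C\|G\|_{C^{2,\alpha}} .
\end{equation}
Then $\Ric(\omega^G)=-\omega^G+\chi+dd^cG$, so
\begin{equation}\label{eq:SG}
S(\omega^G)=-n+\tr_{\omega^G}\chi+\Delta_{\omega^G}G .
\end{equation}
For $h\in C^\alpha$ supported in $K$, consider the linear problem
\begin{equation}\label{eq:Poisson}
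\Delta_{\omega^G}\widehat G=h-c\mu,\qquad \int_M\widehat G\,\omega^n=0,\qquad
c=\frac{\int_Mh\,(\omega^G)^n}{\int_M\mu\,(\omega^G)^n}.
\end{equation}

\begin{lem}\label{lem:Poisson}
Problem \eqref{eq:Poisson} has a unique solution $\widehat G=\mathsf T_h(G)$ in $W^{1,2}$. It satisfies
\[
\|\widehat G\|_{L^2}\le C\|h\|_{C^0},\qquad \|\widehat G\|_{C^{2,\alpha}(M)}\le C_1\|h\|_{C^\alpha},
\]
with constants independent of the small function $G$.
\end{lem}

\begin{proof}
The right side has mean zero for $\omega^G$. The Poincar\'e inequality gives a unique weak solution and the $L^2$ bound. Local estimates then bound $\max_K|\widehat G|$. The function $(\widehat G-\max_K\widehat G)_+$ lies in $W^{1,2}$ and vanishes on $K$, which contains the support of the right side. Using it as a test function shows that its gradient vanishes, so it is zero. The same argument applies to $-\widehat G$. Hence $\sup_M|\widehat G|=\max_K|\widehat G|$. The Schauder estimates in quasi coordinates finish the proof.
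\end{proof}

Thus, for small $\nu$ and $\|h\|_{C^\alpha}\le\nu$, the map $\mathsf T_h$ preserves the ball
\[
\mathcal G=\{G:\ \|G\|_{C^{2,\alpha}(M)}\le C_1\nu\}.
\]
This ball is complete for the $L^2$ distance.

\begin{lem}\label{lem:contract}
For $G_1,G_2\in\mathcal G$ we have
\begin{align*}
\|\varphi_{G_1}-\varphi_{G_2}\|_{W^{1,2}}&\le C\|G_1-G_2\|_{L^2},\\
\|\mathsf T_h(G_1)-\mathsf T_h(G_2)\|_{L^2}&\le C\nu\|G_1-G_2\|_{L^2}.
\end{align*}
\end{lem}

\begin{proof}
Write $\omega_l=\omega^{G_l}$, $G=G_1-G_2$ and $\varphi=\varphi_{G_1}-\varphi_{G_2}$. By \eqref{eq:MA} and the mean value theorem,
\begin{equation}\label{eq:diff}
dd^c\varphi\wedge\sum_{j=0}^{n-1}\omega_1^j\wedge\omega_2^{n-1-j}=\omega_1^n-\omega_2^n=B\,(\varphi-G)\,\omega^n
\end{equation}
for a function $B$ with $\frac12\le B\le2$. Multiplying by $\varphi$ and integrating by parts gives the first estimate. It then follows from \eqref{eq:diff} that
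\[
\|(\omega_1^n-\omega_2^n)/\omega^n\|_{L^2}\le C\|G\|_{L^2}.
\]
So the constants in \eqref{eq:Poisson} satisfy $|c_l|\le C\nu$ and $|c_1-c_2|\le C\nu\|G\|_{L^2}$.

Put $\widehat G_l=\mathsf T_h(G_l)$, $W=\widehat G_1-\widehat G_2$ and $\Xi=\sum_{j=0}^{n-2}\omega_1^j\wedge\omega_2^{n-2-j}$. Subtracting the equations $n\,dd^c\widehat G_l\wedge\omega_l^{n-1}=(h-c_l\mu)\omega_l^n$, we get
\begin{align*}
n\,dd^cW\wedge\omega_1^{n-1}={}&-n\,dd^c\varphi\wedge dd^c\widehat G_2\wedge\Xi\\
&+(h-c_1\mu)(\omega_1^n-\omega_2^n)-(c_1-c_2)\mu\,\omega_2^n .
\end{align*}
Multiply by $W$ and integrate. The form $dd^c\widehat G_2\wedge\Xi$ is closed and of size $O(\nu)$. So in the first term on the right we may move one derivative from $\varphi$ to $W$. This gives
\[
\|dW\|_{L^2}^2\le C\nu\big(\|dW\|_{L^2}\|d\varphi\|_{L^2}+\|W\|_{L^2}\|G\|_{L^2}\big).
\]
Since $W$ has mean zero, the Poincar\'e inequality and the first estimate imply the second.
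\end{proof}

\subsection{Proof of Proposition \ref{prop:snc}}
For small $\nu$, Lemma \ref{lem:contract} gives a unique fixed point $G_h\in\mathcal G$ of $\mathsf T_h$. Put $u_h=\varphi_{G_h}$. By \eqref{eq:SG} and \eqref{eq:Poisson},
\[
F_h=\tr_{\omega_h}\chi-c\mu .
\]
Since $\chi\ge0$, the first term lies between $(1-C\nu)m$ and $(1+C\nu)m$. The second is at most $C\nu m$ in absolute value. This proves (A1) for small $\nu$.

The map $h\mapsto\mathsf T_h(G)$ is linear, and it is bounded from $C^0$ to $L^2$. So $G_h$ and $u_h$ are Lipschitz functions of $h$ in these norms. The $u_h$ are bounded in $C^{4,\alpha}(M)$, and interpolation gives (A2). \qed

\section{Existence of Poincar\'e type cscK metrics}\label{sec:proofs}

We begin with an observation used for both families. Apply Proposition \ref{prop:glue} to the family of Proposition \ref{prop:smooth} or \ref{prop:snc}. Near $D$ the resulting metric is $\omega+dd^cu_h$, with $u_h\in C^{4,\alpha}(M)$, and its scalar curvature is constant. Interior regularity in quasi coordinates bounds all derivatives of $u_h$ near $D$. So the metric is of Poincar\'e type. Its class is $\pi^*\Omega-\sum c_i[E_i]$. The points lie in a fixed compact subset of $M$, they are $\ell$-separated, and $c_i=o(\ell^2)$. By Lemma \ref{lem:kahler}, the class is K\"ahler for small $\ell$.

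\subsection{Proof of Theorem \ref{thm:smooth}}
Suppose that (2) holds. The $E_i$ do not meet $\widetilde D$, so the class restricts to $\Omega|_{D_j}$ on $\widetilde D_j=D_j$. Then (1) follows from Theorem \ref{thm:auvray}.

Conversely, suppose that (1) holds. Propositions \ref{prop:smooth} and \ref{prop:glue} give (2), for every sufficiently negative $\kappa$ and with the stated freedom in the choice of points. The asymptotics follow from \eqref{eq:asymp}, since $u_h\in C^{4,\alpha}_\delta$. \qed

\subsection{Proof of Corollary \ref{cor:all}}
If $n=2$, every K\"ahler class on $D_j$ contains a metric of constant curvature, and Theorem \ref{thm:smooth} applies.

Let $n\ge3$, and fix a K\"ahler form $\omega_X$. On $D_j$ take the constant family $\omega_h=\omega_X|_{D_j}$. It is admissible, with $K=D_j$, for any $\kappa$ less than the minimum of its scalar curvature. Apply Proposition \ref{prop:glue} on each $D_j$, with the same small $\ell$. We obtain points $p_i\in D$, at mutual distance at least $c\ell$ in $X$, and numbers $c_i=o(\ell^2)$.

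Let $X_1$ be the blow-up of $X$ at these points. By Lemma \ref{lem:kahler}, the class $\pi^*[\omega_X]-\sum c_i[E_i]$ is K\"ahler on $X_1$. The strict transform of $D_j$ is the blow-up of $D_j$ at the points which lie on it, and the restricted class is the one which contains the cscK metric just constructed. Now apply Theorem \ref{thm:smooth} to $X_1$, choosing the new points outside $\bigcup E_i$. \qed

\subsection{Proof of Theorem \ref{thm:snc}}
If $\chi\equiv0$, the metric of Lemma \ref{lem:tke} is K\"ahler--Einstein and no blow-up is needed. Otherwise, combine Propositions \ref{prop:snc} and \ref{prop:glue}. \qed

\subsection{Proof of Theorem \ref{thm:surface}}
Suppose that (1) holds. No node is blown up, so $\widetilde D$ is isomorphic to $D$. By Theorem \ref{thm:auvray}, each component with its nodes removed has a complete metric of constant curvature and finite area. Neither $\C$ nor $\C^*$ has such a metric, so (2) holds.

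Suppose that (2) holds. If $D$ is smooth, we apply Theorem \ref{thm:smooth}. Otherwise each component contains a node, since $D$ is connected. If $D_j$ has genus $g_j$ and contains $n_j$ nodes, then (2) gives
\begin{equation}\label{eq:hyp}
(K_X+D)\cdot D_j=2g_j-2+n_j>0 .
\end{equation}

Choose a line bundle $\mathcal H$ such that $\mathcal H$ and $\mathcal H-D$ are very ample. Let $Z\in|\mathcal H|$ be a smooth curve which meets $D$ transversally and avoids the nodes. Let $\pi_1:X_1\to X$ be the blow-up at $Z\cap D$, with strict transforms $Z_1$ and $D'$. These two curves are disjoint, and
\[
Z_1\sim D'+\pi_1^*(\mathcal H-D).
\]
Let $s$ and $\sigma$ be defining sections of $Z_1$ and $D'$, and let $\{e_l\}$ be the pull-back of a basis of $H^0(X,\mathcal H-D)$. The sections $s$ and $\sigma e_l$ of $\mathcal O(Z_1)$ have no common zero. So the regularized maximum of
\[
\log|s|^2\qquad\text{and}\qquad\log\sum_l|\sigma e_l|^2
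\]
is the weight of a smooth Hermitian metric on $\mathcal O(Z_1)$, with curvature $\chi_1\ge0$ in the class $2\pi c_1(Z_1)$. Near $D'$ this weight equals $\log|s|^2$, which is pluriharmonic there. Hence $\chi_1$ vanishes near $D'$.

The same sections define a morphism $\Phi$ from $X_1$ to a projective space. An exceptional curve of $\pi_1$ meets $Z_1$ once. Any other irreducible curve $C\not\subset D'$ satisfies
\[
Z_1\cdot C\ge\pi_1^*(\mathcal H-D)\cdot C>0 .
\]
So the only curves contracted by $\Phi$ are the components of $D'$. By adjunction, $K_{X_1}+D'$ has degree $2g_j-2+n_j$ on them, which is positive by \eqref{eq:hyp}. Thus $K_{X_1}+D'$ is $\Phi$-ample, and $K_{X_1}+D'+AZ_1$ is ample for large $A$.

We can therefore apply Theorem \ref{thm:snc} to $(X_1,D')$ with $\chi=A\chi_1$, choosing the points outside the exceptional curves of $\pi_1$. This proves (1). \qed

\medskip
The last argument does not use connectedness once \eqref{eq:hyp} is known. It therefore applies to every simple normal crossing curve whose components, with their nodes removed, are all hyperbolic.

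\end{document}
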